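\documentclass[a4paper]{article}
\usepackage{amsmath,amsthm,amssymb,fullpage,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\def\RR{{\mathbb R}}
\def\EE{{\mathbb E}}
\def\df{{\mathrm d}}
\def\eps{\epsilon}
\def\cK{{\mathcal K}}

\title{Nearest neighbors among long curves\\ with doubly logarithmic approximation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study Approximate Nearest Neighbor (ANN) search under the discrete Fr\'echet distance, for $n$ curves of $m$ vertices in Euclidean space of any dimension $d$. Known data structures either have an approximation factor almost linear in $m$, or need space exponential in a power of $m$. For every fixed $\eps>0$, we achieve approximation factor $O(\log\log m)$ with space $dn^{1+\eps}$, query time $dn^{\eps}$ and polynomial preprocessing, each up to a factor $2^{\mathrm{polylog}(m)}$. This matches the approximation of Indyk's data structure for $\ell_\infty^m$, which is the special case of one-dimensional curves with a known traversal. The proof has two parts. The first shows that any dataset without a dense cluster has a small certificate that most of its pairs are far apart. It halves the curves $\log m$ times, yet loses only a factor $5$ in distance overall. The second part turns such a certificate into data-dependent filters.
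\end{abstract}

\section{Introduction}

Trajectories, time series and molecular backbones are commonly stored as polygonal curves, and a basic task is to retrieve the stored curve that best resembles a query. Two curves must be aligned before they are compared, and the number of alignments is exponential in their length. We ask how much this freedom costs in proximity search.

A \emph{curve} is a sequence $x=x_1,\dots,x_m$ of points in a normed space. A \emph{traversal} of two curves is a sequence of index pairs that starts at their first vertices, ends at their last vertices, and in each step increases one or both indices by one. The \emph{Discrete Fr\'echet Distance} (DFD) $\df(x,y)$ is the minimum, over all traversals, of the largest distance between paired vertices. It satisfies the triangle inequality. Repeating a vertex does not change it, so we pad all curves to exactly $m\ge4$ vertices.

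\begin{definition}[Near neighbor, ANN]
The input consists of $n$ curves, a radius $r>0$ and a factor $c>1$. A data structure for the \emph{$c$-approximate near neighbor} problem takes a query curve $q$ and, if some input curve is within distance $r$ of $q$, reports one within distance $cr$. In the \emph{ANN} problem no radius is given, and the reported curve must be at most $c$ times as far from $q$ as the nearest one.
\end{definition}

Success probabilities refer to an arbitrary query chosen independently of the random choices. We work on a real RAM that evaluates powers and samples uniform and normal variables. We write $[m]=\{1,\dots,m\}$, and $p^*=p/(p-1)$ for the exponent conjugate to $p$. Throughout, $\eps\in(0,1]$ is fixed.

\subsection{Previous work}

Indyk~\cite{I02} gave the first data structure for DFD, by cutting curves into blocks and searching in a product metric. For a constant $t$, the approximation is $O((\log m+\log\log n)^{t-1})$ and the space is exponential in $m^{1/t}$. Driemel and Silvestri~\cite{DS17} used locality-sensitive hashing. In fixed dimension, they obtain approximation $O(m/t)$ with an overhead of $m^{O(t)}$. Emiris and Psarros~\cite{EP} reached factors arbitrarily close to $1$ by building one data structure per traversal. Filtser, Filtser and Katz~\cite{FFK} then reduced the query time to $O(md)$, with space exponential in $md$. Results for the continuous Fr\'echet distance with small approximation factors are likewise exponential in the length of the query~\cite{BDNP22,CH23}. In all these works, space polynomial in $n$ and approximation $m^{1-\Omega(1)}$ come with a factor $2^{m^{\Omega(1)}}$.

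The natural benchmark is $\ell_\infty^m$. A bounded subset of it embeds isometrically into DFD by $v\mapsto(v_i+i\Delta)_{i\le m}$, where a large $\Delta$ forces the diagonal traversal. For $\ell_\infty^m$, Indyk~\cite{I01} achieved approximation $O(\log\log m)$ with space about $n^{1+\eps}$. To our knowledge, no better factor is known with polynomial space and query time $n^{\eps}$. It is optimal for decision trees and for data structures making a constant number of probes~\cite{ACP08}; see also~\cite{KP12}. Factors below $3$ are hard under the Strong Exponential Time Hypothesis~\cite{DS17}.

\subsection{Our contribution}

We show that the approximation factor of $\ell_\infty^m$ is attainable for DFD. Our main result, Theorem~\ref{Tmain}, is an $O(\log\log m)$-approximate data structure for curves in $\ell_2^d$ with
\[
\text{space } d\,n^{1+\eps}\,2^{O(\log^8 m)}\qquad\text{and}\qquad\text{query time } d\,n^{\eps}\,2^{O(\log^8 m)}.
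\]
The approximation depends on neither $n$ nor $d$. With such resources, the best previous factor was $m/\mathrm{polylog}(m)$, even in the plane; see Table~\ref{tab}. The overhead in $m$ is quasi-polynomial rather than polynomial. It is $n^{o(1)}$ whenever $\log m=o(\log^{1/8}n)$, and in particular for curves of polylogarithmic length. In that range, a factor $o(\log\log m)$ would improve on~\cite{I01} for points in $\ell_\infty^m$.

\begin{table}[ht]\centering\small
\begin{tabular}{|l|l|l|l|}\hline
Space & Query & Approx. & Comments\\\hline\hline
$O(m^2|X|)^{tm^{1/t}}n^{2t}$ & $(m\log n)^{O(t)}$ & $O((\log m+\log\log n)^{t-1})$ & metric $X$, \cite{I02}\\
$m^{O(t)}n\log n$ & $m^{O(t)}\log n$ & $O(m/t)$ & fixed $d$, \cite{DS17}\\
$(nm)^{O(m/\eta^2)}+O(dmn)$ & $\tilde O(d\,2^{4m}\log n)$ & $1+\eta$ & $\ell_2^d$, \cite{EP}\\
$n\cdot O(1/\eta)^{md}$ & $O(md)$ & $1+\eta$ & $\ell_2^d$, \cite{FFK}\\\hline
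$d\,n^{1+\eps}2^{O(\log^8m)}$ & $d\,n^{\eps}2^{O(\log^8m)}$ & $O(\log\log m)$ & $\ell_2^d$, Thm~\ref{Tmain}\\\hline
\end{tabular}
\caption{\label{tab}Near neighbor search under DFD. Here $t$ and $\eta$ are trade-off parameters.}
\end{table}

The obvious recursion halves the curves and loses some accuracy at each of $\log m$ levels. We avoid this loss by maintaining six sets of data curves. Consecutive sets cannot be certified to be far apart, while many pairs from the two end sets are truly far. Each time the curves are halved, we restore this configuration by passing to subsets. Only the sizes of the sets deteriorate, and the number of links stays at five. At single vertices the configuration is impossible, so a certificate must exist.

The certificate concerns pairs of data curves. To use it for queries, we derive from it convex sets $\cK_0(z),\dots,\cK_L(z)$ for an arbitrary curve $z$, with $\cK_t(z)\subseteq\cK_{t+1}(z')$ whenever $\df(z,z')\le1$. We measure them in $L^{p}$ norms, where $p-1$ grows geometrically with $t$, from $1/\mathrm{polylog}(m)$ to $\mathrm{polylog}(m)$. This takes $L=O(\log\log m)$ steps. At some step the norm must jump, and duality turns the jump into a filter.

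Several ingredients have precedents. Guessing where to cut a curve is from~\cite{I02}. Removing dense balls and partitioning the rest is from~\cite{I01}, and underlies~\cite{ANNRW18}. Our certificates resemble the communication protocols from which Andoni, Jiang and Weinstein~\cite{AJW25} build data structures. Their construction uses density increments in the spirit of~\cite{RM99}, made algorithmic by backtracking as in~\cite{Coq95}. The sets $\cK_t$ adapt feasible interpolation from proof complexity~\cite{Kra97}. The exponents are those of hypercontractivity, which is used for lower bounds in~\cite{ALRW17}. The final sampling step is a weighted relative of the filters in~\cite{CP17}.

Section~\ref{Scert} constructs the certificates, and Section~\ref{Sfilt} converts them to filters. Section~\ref{Scurves} assembles the data structure and gives some consequences. We close with open questions.

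\section{Certificates for far curves}\label{Scert}

In this section and the next, curves lie in $\ell_\infty^h$, and $k$ is an integer with $m,h\le2^k$. We fix a finite family $P$ of curves, with uniform probability measure $\mu$, and a radius $R>0$.

\subsection{Windows and certificates}

A \emph{window} is a nonempty interval $I=[i,i']$ of $[m]$, and $x[I]$ is the corresponding subcurve of $x$. A \emph{split} of $I$ is a pair of windows $I^0=[i,s]$, $I^1=[s',i']$ with $s'\in\{s,s+1\}$. A window has at most $2m$ splits. A \emph{test} is one of the $2h$ functions $f(x[I])=\max_{i\in I}\pm(x_i)_c$, given by a sign and a coordinate $c$.

\begin{lemma}\label{Lwin}
Let $x,y$ be curves and $I,J$ windows.
\begin{itemize}
\item[(a)] For all splits of $I$ and $J$, $\df(x[I],y[J])\le\max_{b\in\{0,1\}}\df(x[I^b],y[J^b])$.
\item[(b)] For every split of $I$, some split of $J$ gives equality in (a).
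\item[(c)] Every test satisfies $|f(y[J])-f(x[I])|\le\df(x[I],y[J])$. If $|I|=1$, then some test satisfies $f(y[J])-f(x[I])=\df(x[I],y[J])$.
\end{itemize}
\end{lemma}
\begin{proof}
For (a), concatenate the two traversals. For (b), cut an optimal traversal at a pair with first index $s$ if $s'=s$, and otherwise at the step where the first index goes from $s$ to $s+1$. The inequality in (c) holds because a traversal pairs every vertex. If $|I|=1$, take the coordinate and sign that realize the largest distance from that vertex to $y[J]$.
\end{proof}

A \emph{box} is a triple $(S,T,W)$, where $S,T\subseteq P$ and $W$ is a list of at most $2k+1$ pairs of windows. It stands for the pairs $(x,y)\in S\times T$ with $\df(x[I],y[J])\le R$ for all $(I,J)\in W$. A certificate bounds the measure of these pairs. We write $(S,T)$ when the list is understood, and $W_0$ for the list whose only entry is $([m],[m])$.

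\begin{definition}[Certificate]
A \emph{certificate} for $(S,T,W)$ is a finite tree whose root is labeled by this box and has one of the following types.
\begin{itemize}
\item An \emph{open leaf}. This is always allowed.
\item A \emph{closed leaf}. It names $(I,J)\in W$, a test $f$ and a number $\theta$ such that $f(x[I])\le\theta$ for all $x\in S$, and $f(y[J])>\theta+R$ for all $y\in T$.
\item A \emph{left partition}. It partitions $S$, and its children are certificates for $(S',T,W)$, one for each part $S'$. A \emph{right partition} does the same with $T$.
\item A \emph{split node}. It names $(I,J)\in W$ and one split of $I$. For every split of $J$, it has a child that is a certificate for $(S,T,W')$, where $W'$ is $W$ extended by $(I^0,J^0)$ and $(I^1,J^1)$.
\end{itemize}
The \emph{cost} is the sum of $\mu(S')\mu(T')$ over the labels $(S',T',W')$ of the open leaves. The certificate is \emph{$\kappa$-cheap} if its cost is at most $\kappa\,\mu(S)\mu(T)$.
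\end{definition}

\subsection{A dialogue}

We construct certificates through a dialogue between a deterministic \emph{builder} and an \emph{oracle}. A \emph{request} of the builder consists of a level $\kappa$ and a family of boxes. The oracle either \emph{grants} it, by supplying a $\kappa$-cheap certificate for one of the boxes, or \emph{refuses}. Refusals need not be truthful. A box is \emph{$\kappa$-dense} if it belongs to a refused request of level at least $\kappa$.

The builder \emph{wins} by constructing a certificate that would have granted a refused request. We require that it be made by putting at most two levels of nodes on top of leaves and of certificates granted \emph{after} that refusal. Every winning certificate below has this form. The phrase ``the builder obtains'' always means ``unless it wins first''. The oracle is eliminated in Theorem~\ref{Tcert}.

We use the parameters
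\[
\gamma=2^{-k},\qquad \kappa_i=\frac{\gamma}{20\,(40m)^{i}},\qquad \delta_i=\frac{1}{2\cdot8^{i}},\qquad \tau=2^{-20k^2},\qquad\sigma=2^{-c_0k^5},
\]
for $0\le i\le k$. They satisfy $\kappa_i\ge100\tau$ and $\delta_i\ge4h\tau$. A set is \emph{large} if its measure is at least $\sigma$. A \emph{shrinking} replaces a set by a subset of relative measure at least $\tau^2$. Every set that the builder retains will come from $P$ by $O(k^3)$ shrinkings, where the implied constant does not depend on $\sigma$. We fix the absolute constant $c_0$ so that all these sets are large.

A set $C$ is a \emph{right $\kappa$-core} for $A$ if $(A,T)$ is $\kappa$-dense for every large $T\subseteq C$. It is a \emph{left $\kappa$-core} for $B$ if $(T,B)$ is $\kappa$-dense for every large $T\subseteq C$. Subsets of cores are cores.

To \emph{peel} $C$ against $A$ at level $\kappa$, the builder repeatedly requests a $\kappa$-cheap certificate for some $(A,T)$, with $T$ a large subset of the remaining part $C'$ of $C$, and deletes the granted $T$. A refusal ends the peeling and makes $C'$ a right $\kappa$-core. At any moment, one partition node gives a $\kappa$-cheap certificate for $(A,C\setminus C')$. With an open leaf for $C'$, it gives a certificate for $(A,C)$ of cost at most
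\begin{equation}\label{Epeel}
\mu(A)\bigl(\kappa\,\mu(C)+\mu(C')\bigr).
\end{equation}
Peeling the left side of a box is symmetric.

\begin{lemma}\label{Lmoves}
With one refusal, the builder can do each of the following.
\begin{itemize}
\item[(a)] If $(A,C)$ is $2\kappa$-dense, obtain a right $\kappa$-core $C'\subseteq C$ for $A$ with $\mu(C')\ge\kappa\mu(C)$. Symmetrically, it can obtain a left $\kappa$-core $A'\subseteq A$ for $C$ with $\mu(A')\ge\kappa\mu(A)$.
\item[(b)] If $(A,C,W)$ is $\kappa$-dense, $(I,J)\in W$, and a split of $I$ is given, obtain a split of $J$ for which $(A,C)$ is $\kappa/(2m)$-dense under the extended list.
\end{itemize}
\end{lemma}
\begin{proof}
For (a), peel at level $\kappa$. If the remaining measure falls below $\kappa\mu(C)$, then~\eqref{Epeel} wins. For (b), request a $\kappa/(2m)$-cheap certificate for each split of $J$ in turn, until one is refused. If all are granted, a split node wins.
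\end{proof}

The next notion says that any two sets of non-negligible size at the ends of two consecutive links are connected through the middle. Each link has its own list.

\begin{definition}[Bridge]
A triple $(A,C,B)$ is a \emph{$\kappa$-bridge} under lists $W,W'$ if $(S,T,W)$ and $(T,O,W')$ are $\kappa$-dense for all $S\subseteq A$, $T\subseteq C$ and $O\subseteq B$ of relative measure at least $\tau$, $1/3$ and $\tau$, respectively.
\end{definition}

\begin{lemma}\label{Lbridge}
Let $C$ be a right $\kappa$-core for $A$ and a left $\kappa$-core for $B$, where $\kappa\ge20\tau$. With $O(k^2)$ refusals and shrinkings, the builder obtains a $\kappa/10$-bridge $(A',C',B')$ with $A'\subseteq A$, $C'\subseteq C$ and $B'\subseteq B$.
\end{lemma}
\begin{proof}
The builder works in rounds. It maintains $(A,C,B)$ and levels $a,b\ge\kappa$ such that $C$ is a right $a$-core for $A$ and a left $b$-core for $B$.

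A round starts on the left, with $A'=A$. While $\mu(A')\ge\tau\mu(A)$, the builder requests an $a/10$-cheap certificate for some $(S,T)$ with
\[
S\subseteq A',\quad\mu(S)\ge\tau^2\mu(A),\qquad T\subseteq C,\quad\mu(T)\ge\mu(C)/3,
\]
and deletes the granted $S$ from $A'$. If a request is refused, then $A'$ satisfies the left half of the definition of a $\kappa/10$-bridge, and we say that the left side \emph{passes}.

Otherwise, let $(S_j,T_j)$ be the granted pairs. For each $j$ in turn, the builder peels $C\setminus T_j$ against $S_j$ at level $1.2a$, as long as the remaining measure is at least $\tau\mu(C)$. Suppose that nothing is refused. Partition $A$ into $A'$ and the sets $S_j$. For each $j$, partition $C$ into $T_j$, the peeled sets and the remainder. With open leaves for $A'$ and the remainders, this is a certificate for $(A,C)$ of cost at most
\[
\Bigl(\tau+\frac a{10}+1.2a\cdot\frac23+\tau\Bigr)\mu(A)\mu(C)\le a\,\mu(A)\mu(C),
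\]
which wins. So some peeling ends in a refusal. Its remainder has measure at least $\tau\mu(C)$ and is a right $1.2a$-core for $S_j$. The builder replaces $A$ by $S_j$, $C$ by that remainder, and $a$ by $1.2a$, and starts a new round. The new $C$ is still a left $b$-core for $B$.

If the left side passes, the builder treats the right side symmetrically. If that passes too, then $(A',C,B')$ is the required bridge. If not, $B$ and $C$ shrink, $b$ is multiplied by $1.2$, and a new round starts with the same $A$ and $a$.

Each round has at most two refusals. Once $a$ or $b$ reaches $1$, an open leaf wins. Hence there are $O(\log(1/\kappa))=O(k^2)$ rounds.
\end{proof}

A bridge can be rebuilt after its ends are restricted and its windows are split.

\begin{lemma}\label{Lrebuild}
Let $(A,C,B)$ be a $\kappa_i$-bridge under $W,W'$, where $i<k$, $(I,J)\in W$ and $(J,K)\in W'$. Let $S\subseteq A$ and $O\subseteq B$ have relative measure at least $\tau$, and let a split of $I$ be given. With $O(k^2)$ refusals and shrinkings, the builder obtains splits of $J$ and $K$, and a $\kappa_{i+1}$-bridge $(A',C',B')$ under the extended lists, with $A'\subseteq S$ and $B'\subseteq O$.
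\end{lemma}
\begin{proof}
Peel $C$ against $S$ at level $\kappa_i$. If a third of $C$ is deleted, the builder wins by the definition of a bridge. So more than two thirds of $C$ form a right $\kappa_i$-core for $S$. Likewise, more than two thirds form a left $\kappa_i$-core for $O$. Let $C_1$ be the intersection of the two cores.

Apply Lemma~\ref{Lmoves}(b) and then (a) to $(S,C_1)$. This gives a split of $J$, and a right $\kappa_i/(4m)$-core $C_2\subseteq C_1$ for $S$ under the extension of $W$. The box $(C_2,O,W')$ is $\kappa_i$-dense. The same two steps give a split of $K$, and a left $\kappa_i/(4m)$-core $C_3\subseteq C_2$ for $O$ under the extension of $W'$. Now apply Lemma~\ref{Lbridge} to $(S,C_3,O)$.
\end{proof}

\subsection{Constructing a cheap certificate}

The dialogue starts with the \emph{opening request}. Its level is $\gamma$, and its boxes are all $(S,T,W_0)$ with $S\subseteq T$ and $\mu(S)\ge1/10$.

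\begin{lemma}\label{Lwins}
Suppose that at most a $\sigma^2/2$ fraction of the pairs in $P\times P$ are within distance $5R$. If the opening request is refused, then the builder wins after $O(k^3)$ refusals and $2^{O(k^5)}$ requests, whatever the oracle does.
\end{lemma}
\begin{proof}
A \emph{chain of order $i$} consists of sets $A_0,\dots,A_5$, windows $I_0,\dots,I_5$ with $|I_0|\le2^{k-i}$, and, for each link $(A_{e-1},A_e)$, a list of $2i+1$ pairs containing $(I_{e-1},I_e)$. We require the following.
\begin{itemize}
\item $(A_0,A_1,A_2)$ and $(A_3,A_4,A_5)$ are $\kappa_i$-bridges, and $(A_2,A_3)$ is $\kappa_i$-dense.
\item At least a $\delta_i$ fraction of the pairs $(x,y)\in A_0\times A_5$ are \emph{far}, meaning that $\df(x[I_0],y[I_5])>5R$.
\end{itemize}

\paragraph{The first chain.}
All windows are $[m]$ and all lists are $W_0$. Let $U_5=P$. For $e=5,\dots,1$, peel the left side of $(U_e,U_e)$ at level $\gamma$. If the deleted part reaches measure $1/10$, the builder wins against the opening request. Otherwise the remainder $U_{e-1}\subseteq U_e$ is a left $\gamma$-core for $U_e$. In particular $\mu(U_0)\ge1/2$.

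Lemma~\ref{Lmoves}(a) gives a right $\gamma/2$-core $C\subseteq U_1$ for $U_0$. Lemma~\ref{Lbridge}, applied to $(U_0,C,U_2)$, gives a $\kappa_0$-bridge $(A_0,A_1,A_2)$. Since $A_2\subseteq U_2$, the box $(A_2,U_3)$ is $\gamma$-dense, so we get a right $\gamma/2$-core $O\subseteq U_3$ for $A_2$. In the same way we get a right $\gamma/2$-core $C'\subseteq U_4$ for $O$. Lemma~\ref{Lbridge}, applied to $(O,C',U_5)$, gives the second bridge. The box $(A_2,A_3)$ is $\gamma/2$-dense because $A_3\subseteq O$. Since $\mu(A_0)\mu(A_5)\ge\sigma^2$, at least half of $A_0\times A_5$ is far.

\paragraph{From order $i$ to order $i+1$.}
Suppose that $|I_0|>1$, and split $I_0$ into windows of length at most $2^{k-i-1}$. Let $S$ consist of the $x\in A_0$ that are far from at least a $\delta_i/2$ fraction of $A_5$. Its relative measure is at least $\delta_i/2\ge\tau$. By Lemma~\ref{Lmoves}(a), take a left $\kappa_i/2$-core $O\subseteq A_2$ for $A_3$. Lemma~\ref{Lrebuild} gives splits of $I_1,I_2$ and a $\kappa_{i+1}$-bridge $(A_0',A_1',A_2')$ with $A_0'\subseteq S$ and $A_2'\subseteq O$.

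The box $(A_2',A_3)$ is $\kappa_i/2$-dense. Lemma~\ref{Lmoves}(b) and (a) give a split of $I_3$ and, under the extended list, a right $\kappa_i/(8m)$-core $O'\subseteq A_3$ for $A_2'$, of relative measure at least $\tau$. Let $S'$ consist of the $y\in A_5$ that are far from at least a $\delta_i/4$ fraction of $A_0'$. Since $A_0'\subseteq S$, the relative measure of $S'$ is at least $\delta_i/4\ge\tau$. Lemma~\ref{Lrebuild} gives splits of $I_4,I_5$ and a $\kappa_{i+1}$-bridge $(A_3',A_4',A_5')$ with $A_3'\subseteq O'$ and $A_5'\subseteq S'$.

Now $(A_2',A_3')$ is $\kappa_{i+1}$-dense, and at least a $\delta_i/4$ fraction of $A_0'\times A_5'$ is far. By Lemma~\ref{Lwin}(a), there is $b\in\{0,1\}$ such that at least half of these far pairs stay far on $I_0^b,I_5^b$. The new sets and the windows $I_0^b,\dots,I_5^b$ form a chain of order $i+1$.

\paragraph{The last chain.}
For some $i\le k$ we reach $|I_0|=1$. By Lemma~\ref{Lwin}(c), one test $f$ satisfies $f(y[I_5])-f(x[I_0])>5R$ on at least a $\delta_i/(2h)\ge2\tau$ fraction of $A_0\times A_5$. For a number $\theta$, let
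\[
A_e^-=\{z\in A_e: f(z[I_e])\le\theta+eR\},\qquad A_e^+=A_e\setminus A_e^-.
\]
Each box $(A_{e-1}^-,A_e^+)$ admits a closed leaf, whose cost is zero. Take the least $\theta$ for which $A_0^-$ has relative measure at least $\tau$. Less than a $\tau$ fraction of the pairs have $f(x[I_0])<\theta$, so $A_5^+$ has relative measure at least $\tau$ as well.

One of $A_1^+,A_1^-$ contains half of $A_1$. If $A_2^+$ has relative measure at least $\tau$, then the closed leaf for $(A_0^-,A_1^+)$ or for $(A_1^-,A_2^+)$ wins against the first bridge. Symmetrically, the builder wins if $A_3^-$ has relative measure at least $\tau$. In the remaining case, use a closed leaf for $(A_2^-,A_3^+)$, and open leaves for $(A_2^+,A_3)$ and $(A_2^-,A_3^-)$. This certificate for $(A_2,A_3)$ is $2\tau$-cheap, and it wins.

Each chain takes $O(k^2)$ refusals and shrinkings, which gives the totals of $O(k^3)$. There are $O(k^3/\tau^2)$ loops of requests, each of length at most $2/\sigma$.
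\end{proof}

\begin{theorem}\label{Tcert}
Suppose that at most a $\sigma^2/2$ fraction of the pairs in $P\times P$ are within distance $5R$. In time $\mathrm{poly}(|P|)\,2^{O(k^8)}$, one can find $S\subseteq T\subseteq P$ with $\mu(S)\ge1/10$, and a $\gamma$-cheap certificate for $(S,T,W_0)$ with at most $N=2^{c_1k^8}$ nodes. Here $c_1$ is an absolute constant.
\end{theorem}
\begin{proof}
Let $H=O(k^3)$ and $M=2^{O(k^5)}$ bound the numbers of refusals and requests in Lemma~\ref{Lwins}. Run the builder and refuse everything. When it wins, rewind to the request that it has refuted, keeping all earlier answers. Grant that request with the winning certificate, and again refuse everything that follows. Repeat until the opening request is granted.

Record each run as a binary string, with $0$ for a refusal and $1$ for a grant. Successive strings increase lexicographically. Each has length at most $M$ and at most $H$ zeros. So there are at most $(M+1)^{H+1}=2^{O(k^8)}$ runs.

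We claim that a certificate granted to a request preceded by $j$ refusals has height at most $2(H-j)$. It was built in a run in which that request was refused, so $j<H$. It uses only leaves and certificates granted later in that run, after at least $j+1$ refusals. It adds at most two levels, so the claim follows by induction on the runs. Every node has at most $2/\sigma$ children. Hence all certificates have $2^{O(k^8)}$ nodes, and the time bound follows.
\end{proof}

\section{From certificates to filters}\label{Sfilt}

We now use a certificate to distribute curves into buckets, so that a query needs to visit few of them. We set
\begin{gather*}
\Lambda=\log_2(N/\gamma),\qquad R=L=2\lceil\log_{1+\eps}\Lambda\rceil,\\
\rho=\frac1{40L},\qquad\beta=\frac{\eps\rho^2}{1024},\qquad G=48L^2\Bigl(2+\frac1\beta\Bigr).
\end{gather*}
Note that $N$ does not depend on $R$. We have $L=O(\eps^{-1}\log k)$ and $G^L=2^{o(k)}$. We assume that $k$ exceeds a constant depending on $\eps$, so that
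\begin{equation}\label{Egamma}
26\,\gamma\,G^L<1/4.
\end{equation}

\subsection{Interpolating a certificate}

Take the certificate of Theorem~\ref{Tcert}, and write $(X,Y,W_0)$ for its root box, so that $X\subseteq Y$. Index its open leaves by $j$, and let $S_j,T_j$ be the sets labeling leaf $j$.

We think of an arbitrary curve $z$ as lying between the two sides of the certificate, at distance $t$ from the left side. A \emph{placement} at a node assigns a window $K_e$ of $z$ to each entry $e$ of the node's list. Given $z$, $t$, a node and a placement, we define a family of sets of open leaves, called \emph{outcomes}.
\begin{itemize}
\item The only outcome of an open leaf $j$ is $\{j\}$.
\item A closed leaf naming $e,f,\theta$ has the single outcome $\emptyset$ if $f(z[K_e])\le\theta+t$. Otherwise it has no outcome.
\item An outcome of a left partition is an outcome of any one child.
\item An outcome of a right partition is a union of outcomes, one from every child.
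\item At a split node naming $e$, choose any split of $K_e$, and assign $K_e^0,K_e^1$ to the two new entries. An outcome is a union of outcomes under this placement, one from every child.
\end{itemize}
Partitions pass the placement to their children unchanged. Let $\cK_t(z)$ be the convex hull of the indicator vectors of the outcomes of the root, with placement $[m]$.

\begin{lemma}\label{Linterp}
The sets $\cK_t(z)$ have the following properties.
\begin{itemize}
\item[(a)] If $\df(z,z')\le1$, then $\cK_t(z)\subseteq\cK_{t+1}(z')$.
\item[(b)] If $x\in X$, then some $F\in\cK_0(x)$ is supported on $\{j:x\in S_j\}$.
\item[(c)] If $x\in X$, then every $F\in\cK_L(x)$ satisfies $\sum_{j:\,x\in T_j}F_j\ge1$.
\item[(d)] In time $2^{O(k^8)}$, one can minimize a linear function over $\cK_t(z)$ or find that it is empty.
\end{itemize}
\end{lemma}
\begin{proof}
(a) Suppose that placements $K,K'$ satisfy $\df(z[K_e],z'[K'_e])\le1$ for all $e$. We show by induction on the tree that each outcome for $(z,t,K)$ is an outcome for $(z',t+1,K')$. At a closed leaf this is Lemma~\ref{Lwin}(c). At a split node, Lemma~\ref{Lwin}(b) matches the chosen split of $K_e$ with a split of $K'_e$ that preserves the hypothesis. The other cases are immediate.

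(b) Assign the window $I$ to every entry $(I,J)$, and at left partitions choose the child containing $x$. Every closed leaf reached then has $f(x[I])\le\theta$, and every open leaf reached has $x\in S_j$.

(c) Consider the choices that produce an outcome, and walk down from the root, where $x\in Y$. At a left partition, go to the chosen child. At a right partition, go to the child containing $x$. At a split node, go to the child whose split of $J$ is the chosen split of $K_e$. Along this walk, $x$ stays in the right-hand set, and every entry $(I,J)$ is assigned $J$. The walk cannot end at a closed leaf, since $f(x[J])>\theta+L$ there. So it ends at an open leaf $j$ of the outcome, with $x\in T_j$.

(d) Distinct children have disjoint sets of leaves, so the weight of a union is the sum of the weights. Use dynamic programming over the at most $Nm^{4k+2}$ pairs of a node and a placement. This does not need the sets that label the nodes.
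\end{proof}

\subsection{Filters from correlated vectors}

The next lemma is independent of curves. We write $\EE_x$ for the average over $X$. For a positive probability vector $\pi$, we write $\EE_\pi g=\sum_j\pi_jg_j$. Products and powers of vectors are taken coordinatewise.

\begin{lemma}\label{Lsample}
Let $p,p'>1$ satisfy $(p-1)(p'-1)=1/(1+\eps)$. Let each $x\in X$ have a vector $u(x)\ge0$, with $\EE_x u_j(x)^p\le1$ for all $j$. Let $g\ge0$ satisfy $\EE_\pi g^{p'}\le1$. Draw independent uniform $\xi_j\in[0,1]$, and put
\[
\alpha_j=\Bigl(\frac{\xi_j}{\beta\pi_j}\Bigr)^{1/(1+\eps)},\qquad X_j=\{x\in X:u_j(x)^p\ge\alpha_j\}.
\]
Say that $g$ \emph{visits} the bucket $X_j$ if $g_j^{p'}\ge\alpha_j$. Then
\[
\EE\sum_j|X_j|^{1+\eps}\le2\beta|X|^{1+\eps},\qquad\EE\sum_{j\text{ visited}}|X_j|^{\eps}\le2\beta|X|^{\eps}.
\]
Moreover, if $\EE_\pi u(x)^p\le1$ and $\EE_\pi[u(x)g]\ge2+1/\beta$, then $g$ visits a bucket containing $x$ with probability at least $1/2$.
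\end{lemma}
\begin{proof}
Let $\psi(s)$ be the fraction of $x\in X$ with $u_j(x)^p\ge s$. Then $s\psi(s)\le1$ and $\int_0^\infty\psi\le1$. The density of $\alpha_j$ at $s$ is at most $2\beta\pi_js^\eps$. Therefore
\begin{align*}
\EE\,\psi(\alpha_j)^{1+\eps}&\le2\beta\pi_j\int_0^\infty\psi(s)(s\psi(s))^\eps\,ds\le2\beta\pi_j,\\
\EE\bigl[\psi(\alpha_j)^{\eps}\,\mathbf 1\{\alpha_j\le g_j^{p'}\}\bigr]&\le2\beta\pi_j\int_0^{g_j^{p'}}(s\psi(s))^\eps\,ds\le2\beta\pi_jg_j^{p'}.
\end{align*}
Summing over $j$ gives the two bounds. For the last claim we use that, for all $a,b\ge0$,
\begin{equation}\label{Eyoung}
ab\le a^p+b^{p'}+\min(a^p,b^{p'})^{1+\eps}.
\end{equation}
This is clear if $b\le a^{p-1}$ or $a\le b^{p'-1}$. Otherwise $a>b^{p'-1}>a^{1/(1+\eps)}$, so $a>1$ and $b<a^{(1+\eps)(p-1)}$. Hence $ab\le a^{(1+\eps)p}$, and symmetrically $ab\le b^{(1+\eps)p'}$.

Let $y_j=\beta\pi_j\min(u_j(x)^p,g_j^{p'})^{1+\eps}$. By~\eqref{Eyoung}, $\sum_jy_j\ge1$. Bucket $j$ contains $x$ and is visited with probability $\min(1,y_j)$, independently for different $j$. So the probability that this happens for no $j$ is at most $1/e$.
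\end{proof}

We also need a standard form of convex duality. Let $\cK\subseteq[0,1]^D$ be a nonempty polytope, given by a routine for linear minimization. Let $\|\cdot\|$ be a weighted mixed $\ell_p$ norm, with dual norm $\|\cdot\|_*$. By the minimax theorem,
\[
\min_{F\in\cK}\|F\|=\max_{w\ge0,\ \|w\|_*\le1}\ \min_{F\in\cK}\langle w,F\rangle.
\]
The ellipsoid method~\cite{GLS88} solves both problems to additive error $\theta/2$ in polynomial time. It therefore returns one of two answers for a threshold $\theta$. A \emph{primal answer} is an $F\in\cK$ with $\|F\|\le2\theta$, given as a convex combination of outputs of the routine. A \emph{dual answer} is a $w\ge0$ with $\|w\|_*\le1$ and $\langle w,F\rangle\ge\theta$ for all $F\in\cK$.

\begin{theorem}\label{Tfilter}
Suppose that at most a $\sigma^2/2$ fraction of the pairs in $P\times P$ are within distance $5L$. In time $\mathrm{poly}(|P|)\,2^{O(k^8)}$, one can compute a set $P^*\subseteq P$ of size $\lceil\rho|P|\rceil$, and then sample at most $2N$ buckets $B\subseteq P^*$ and a rule that tells a query which buckets to visit. The rule takes space and time $2^{O(k^8)}$. For every curve $q$,
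\[
\EE\sum_B|B|^{1+\eps}\le4\beta|P|^{1+\eps},\qquad\EE\sum_{B\text{ visited by }q}|B|^\eps\le2\beta|P|^\eps.
\]
If $x\in P^*$ and $\df(x,q)\le1$, then $q$ visits a bucket containing $x$ with probability at least $1/2$.
\end{theorem}
\begin{proof}
Put $s_j=|S_j|/|X|+\gamma/N$ and $c_j=|T_j\cap X|/|X|+\gamma/N$. The certificate costs at most $\gamma\mu(X)$, and $\mu(X)\ge1/10$. Hence
\[
\sum_js_jc_j\le10\gamma+3\gamma=13\gamma,\qquad s_j,c_j\ge2^{-\Lambda}.
\]
For $0\le t\le L$, let
\[
p_t=1+(1+\eps)^t/\Lambda,\qquad\theta_t=13\gamma\,G^t.
\]
Then $1-1/p_0\le1/\Lambda$ and $1/p_L\le1/\Lambda$.

\paragraph{Finding a jump.}
Let $\mathcal P_t$ consist of all $F=(F(x))_{x\in X}$ such that $F(x)\in\omega(x)\cK_t(x)$ for some weights $\omega(x)\in[0,1]$ with $\EE_x\omega(x)=1-t/(2L)$. This is a polytope, and it is nonempty by Lemma~\ref{Linterp}(a,b). To minimize a linear function over it, minimize separately for each $x$, and put the weight on the $x$ with the smallest minima. We use the norm
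\[
\|F\|_{(t)}=\sum_jc_j\|F_j\|_{p_t},\qquad\text{where }\|F_j\|_p=(\EE_x|F_j(x)|^p)^{1/p}.
\]
Under the pairing $\EE_x\langle w(x),F(x)\rangle$, the dual norm is $\max_j\|w_j\|_{p_t^*}/c_j$. For each even $t$, compute an answer for the threshold $\theta_t$.

At $t=0$ we take the vectors of Lemma~\ref{Linterp}(b). They form a primal answer, because
\[
\|F\|_{(0)}\le\sum_jc_js_j^{1/p_0}\le2\sum_jc_js_j\le2\theta_0.
\]
At $t=L$, Lemma~\ref{Linterp}(c) and H\"older's inequality show that every $F\in\mathcal P_L$ satisfies
\[
\frac12\le\sum_j\EE_x\bigl[F_j(x)\mathbf 1\{x\in T_j\}\bigr]\le\sum_j\|F_j\|_{p_L}c_j^{1-1/p_L}\le2\|F\|_{(L)}.
\]
By~\eqref{Egamma}, the answer at $t=L$ is dual. So we can fix an even $t$ with a primal answer $F$, with weights $\omega$, such that the answer $w$ at $t+2$ is dual.

\paragraph{The buckets.}
Define
\begin{gather*}
a_j=\|F_j\|_{p_t}+\frac{\theta_t}{Nc_j},\qquad Z=\sum_jc_ja_j\le3\theta_t,\qquad\pi_j=\frac{c_ja_j}Z,\\
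u_j(x)=\frac{F_j(x)}{8La_j},\qquad v_j(x)=\frac{w_j(x)}{8Lc_j}.
\end{gather*}
For every $j$, both $\EE_xu_j(x)^{p_t}$ and $\EE_xv_j(x)^{p_{t+2}^*}$ are at most $1/(8L)$. Consider the following conditions on $x\in X$:
\begin{equation}\label{Egood}
\omega(x)\ge\frac1{2L},\quad\min_{E\in\cK_{t+2}(x)}\langle w(x),E\rangle\ge\theta_{t+2},\quad\EE_\pi u(x)^{p_t}\le1,\quad\EE_\pi v(x)^{p_{t+2}^*}\le1.
\end{equation}
The first holds on at least a $1-(t+1)/(2L)$ fraction of $X$. The second fails on less than a $1-(t+2)/(2L)$ fraction. Otherwise we could put all the weight of a point of $\mathcal P_{t+2}$ on the failures, and $w$ would not be a dual answer. By Markov's inequality, each of the last two fails on at most a $1/(8L)$ fraction. So at least $|X|/(4L)\ge\rho|P|$ curves satisfy~\eqref{Egood}, and we choose $P^*$ among them.

We sample two families of buckets by Lemma~\ref{Lsample}, and intersect all buckets with $P^*$. The first family uses $u$ and $(p,p')=(p_t,p_{t+1}^*)$. The second uses $v$ and $(p,p')=(p_{t+2}^*,p_{t+1})$. Both pairs satisfy $(p-1)(p'-1)=1/(1+\eps)$.

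\paragraph{The query.}
If $\cK_{t+1}(q)$ is empty, then $q$ visits nothing. Otherwise it computes an answer for $\cK_{t+1}(q)$, with norm $(\EE_\pi|E/a|^{p_{t+1}})^{1/p_{t+1}}$ and threshold $G$. The answer determines a family and a vector $g$, as follows. To check the correlations, let $x\in P^*$ satisfy $\df(x,q)\le1$, so that
\[
\emptyset\ne\cK_t(x)\subseteq\cK_{t+1}(q)\subseteq\cK_{t+2}(x).
\]

A dual answer amounts to a vector $g\ge0$ with $\EE_\pi g^{p_{t+1}^*}\le1$ and $\EE_\pi[gE/a]\ge G$ for all $E\in\cK_{t+1}(q)$. The query uses $g$ in the first family. Taking $E=F(x)/\omega(x)$ gives
\[
\EE_\pi[u(x)g]\ge\frac{\omega(x)G}{8L}\ge\frac G{16L^2}.
\]

For a primal answer $E$, let $g=E/(2Ga)$, so that $\EE_\pi g^{p_{t+1}}\le1$. The query uses $g$ in the second family. Since $E\in\cK_{t+2}(x)$,
\[
\EE_\pi[v(x)g]=\frac{\langle w(x),E\rangle}{16LGZ}\ge\frac{\theta_{t+2}}{48LG\,\theta_t}=\frac G{48L}.
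\]

In both cases the correlation is at least $2+1/\beta$, and $g$ does not depend on the sampling. All claims now follow from Lemma~\ref{Lsample}. The rule stores only $t$, $a$, $\pi$, the sampled thresholds, and the certificate without its sets.
\end{proof}

\section{Polygonal curves}\label{Scurves}

We pass from $\ell_2^d$ to $\ell_\infty^h$ by a Gaussian projection. Since we use fresh projections at every node of the data structure, $h$ need not depend on $n$.

\begin{lemma}\label{Lgauss}
Let $\Gamma$ be an $h\times d$ matrix of independent $N(0,1)$ variables, where $h$ exceeds an absolute constant. Apply $\phi(v)=\Gamma v/(2\sqrt{\ln h})$ to each vertex of a curve. For any curves $x,y$ in $\ell_2^d$, their images in $\ell_\infty^h$ satisfy
\[
\Pr[\df(\phi x,\phi y)>\df(x,y)]\le\frac{4m}h,\qquad\Pr[\df(\phi x,\phi y)<\df(x,y)/2]\le m^2e^{-h^{1/3}}.
\]
\end{lemma}
\begin{proof}
A standard normal variable exceeds $2\sqrt{\ln h}$ in absolute value with probability at most $2h^{-2}$. It exceeds $\sqrt{\ln h}$ with probability at least $h^{-2/3}$. Hence $\|\phi(v)\|_\infty>\|v\|_2$ with probability at most $2/h$, and $\|\phi(v)\|_\infty<\|v\|_2/2$ with probability at most $e^{-h^{1/3}}$. Apply the first bound to the at most $2m$ pairs of an optimal traversal, and the second to all $m^2$ pairs of vertices.
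\end{proof}

\begin{theorem}\label{Tmain}
For every fixed $\eps\in(0,1]$, there is a data structure for the $O(\log\log m)$-approximate near neighbor problem under the DFD of curves in $\ell_2^d$, with expected space and expected query time
\[
d\,n^{1+\eps}\,2^{O(\log^8m)}\qquad\text{and}\qquad d\,n^{\eps}\,2^{O(\log^8m)}.
\]
The expected preprocessing time is $\mathrm{poly}(n,d)\,2^{O(\log^8m)}$. Each query succeeds with probability at least $2/3$.
\end{theorem}
\begin{proof}
Rescale so that $r=1$. Let $h=2^k$, where $k$ is the larger of $2\lceil\log_2m\rceil$ and a constant depending on $\eps$. Since $\sigma=2^{-O(k^5)}$ and $1/\rho=O(\log k)$, we can choose this constant so that~\eqref{Egamma} holds and
\[
8m/h\le\rho/8,\qquad m^2e^{-h^{1/3}}\le\sigma^2/8.
\]
The approximation factor will be $10L+1=O(\log\log m)$.

\paragraph{Construction.}
We build a tree recursively, starting from the whole input. Consider a node with set $P$. While some remaining curve has at least $\sigma^2|P|/16$ remaining curves within distance $10L$, itself included, record it as a \emph{center} and delete those curves. There are at most $16/\sigma^2$ centers. Let $P'$ be what remains. If $|P'|<|P|/2$, then $P'$ is the only child. Empty children are always omitted.

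Otherwise, at most a $\sigma^2/8$ fraction of $P'\times P'$ is within distance $10L$. By Lemma~\ref{Lgauss}, the expected fraction of pairs whose images under $\phi$ are within distance $5L$ is at most $\sigma^2/4$. So the family $\phi(P')$ satisfies the hypothesis of Theorem~\ref{Tfilter} with probability at least $1/2$. A \emph{trial} draws $\phi$ until this happens, and then applies that theorem. We say that the trial \emph{selects} the curves of $P^*$.

First run $\Theta(\rho^{-1}\log(2n))$ independent pilot trials. Call a curve \emph{served} if at least a $\rho/2$ fraction of them select it. Every trial selects at least $\rho|P'|$ curves, so at least $\rho|P'|/2$ curves are served. By a Chernoff bound, a curve whose probability of selection is below $\rho/4$ is served with probability at most $1/(12n)$.

Discard the pilot trials, and run $64/\rho$ fresh ones. The node stores their projections and rules. Its children are all their buckets, and the set of unserved curves of $P'$. Every child is a proper subset of $P$.

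\paragraph{Query.}
At a node, compare $q$ with all centers, and report one if it is within distance $10L+1$. Otherwise, recurse into the child that is not a bucket and, for each trial, into the buckets visited by $\phi q$.

\paragraph{Correctness.}
Fix an input curve $x$ with $\df(x,q)\le1$. We show by induction on $|P|$ that a search from a node with $x\in P$ reports a curve with probability at least $3/4-|P|/(12n)$. If $x$ is deleted, its center is within distance $10L+1$ of $q$. If $x$ passes to the child that is not a bucket, induction gives probability at least $3/4-(|P|-1)/(12n)$.

Suppose that $x$ is served, and that its probability of selection is at least $\rho/4$. Conditioning on the acceptance of $\phi$ at most doubles probabilities, so a trial has $\df(\phi x,\phi q)>1$ with probability at most $8m/h\le\rho/8$. Thus, with probability at least $\rho/8$, a fresh trial selects $x$ and keeps it within distance $1$ of the query. Given this, a bucket containing $x$ is visited with probability at least $1/2$. The search from that bucket succeeds with probability at least $1/2$, by induction. So all fresh trials fail with probability at most $(1-\rho/32)^{64/\rho}<1/4$.

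The only remaining event is that $x$ is served although its probability of selection is below $\rho/4$. It has probability at most $1/(12n)$, which completes the induction.

\paragraph{Complexity.}
The child that is not a bucket has size at most $(1-\rho/2)|P|$. Since $64\beta/\rho=\eps\rho/16$, Theorem~\ref{Tfilter} gives
\begin{align*}
\EE\sum_{\text{children }C}|C|^{1+\eps}&\le\Bigl(1-\frac\rho2+\frac{\eps\rho}4\Bigr)|P|^{1+\eps}\le\Bigl(1-\frac\rho4\Bigr)|P|^{1+\eps},\\
\EE\sum_{\text{visited children }C}|C|^{\eps}&\le\Bigl(1-\frac{\eps\rho}2+\frac{\eps\rho}8\Bigr)|P|^{\eps}\le\Bigl(1-\frac{\eps\rho}4\Bigr)|P|^{\eps}.
\end{align*}
By induction, the expected number of nodes is at most $4n^{1+\eps}/\rho$, and a query visits at most $4n^\eps/(\eps\rho)$ of them in expectation. Each node takes space and query time $d\,2^{O(k^8)}$, and expected preprocessing time $\mathrm{poly}(n,d)\,2^{O(k^8)}$.
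\end{proof}

We record three consequences.

\paragraph*{Nearest neighbors.}
In any metric space, ANN reduces to the approximate near neighbor problem with polynomial preprocessing. The reduction loses a constant factor in approximation, and factors polylogarithmic in $n$ in space and query time~\cite{HIM12}. We amplify Theorem~\ref{Tmain} by $O(\log n)$ repetitions and absorb the logarithms by halving $\eps$.

\begin{corollary}
The bounds of Theorem~\ref{Tmain} also hold for the ANN problem.
\end{corollary}

\paragraph*{Other ground metrics.}
For curves in $\ell_\infty^d$, the proof of Theorem~\ref{Tmain} applies with $h=d$, with $k=O(\log(md))$, and with the identity in place of $\phi$. A finite metric space $X$ embeds isometrically into $\ell_\infty^{|X|}$, so this covers the setting of~\cite{I02} with $d=|X|$.

\begin{corollary}
For curves in $\ell_\infty^d$, one obtains approximation $O(\log\log(md))$ with expected space $n^{1+\eps}2^{O(\log^8(md))}$ and expected query time $n^{\eps}2^{O(\log^8(md))}$.
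\end{corollary}

\paragraph*{Continuous Fr\'echet distance.}
Subdivide every edge into pieces of length at most $r$. The DFD of the resulting curves is at least their continuous Fr\'echet distance, and exceeds it by at most $r$~\cite{EM94}. We apply Theorem~\ref{Tmain} with radius $2r$.

\begin{corollary}
If input and query curves have arc length at most $\lambda r$, then Theorem~\ref{Tmain} holds for the continuous Fr\'echet distance, with $m$ replaced by $m+\lceil\lambda\rceil$.
\end{corollary}

\section{Conclusion}

Up to a quasi-polynomial overhead in the length, curves under DFD can be searched with the approximation factor known for points in $\ell_\infty^m$. We have not optimized the exponent $8$, and the construction is not meant to be practical. The main open question is whether the overhead can be made polynomial in $m$. This seems to need a new idea, since recording the positions of $\log m$ splits already takes about $\log^2m$ bits.

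Two further questions remain. One is to reduce the dependence of the query time on $n$ to polylogarithmic, as in~\cite{I01}. The other is to remove the bound on the arc length in the continuous case. Our argument does not extend to Dynamic Time Warping, which satisfies neither Lemma~\ref{Lwin} nor the triangle inequality.

\end{document}
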